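\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\EE}{\mathbb E}
\newcommand{\Capk}{\operatorname{Cap}_k}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[The singular $\sigma_k$-Yamabe problem for perfect sets]{Solutions to the singular $\sigma_k$-Yamabe problem with perfect singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{singular $\sigma_k$-Yamabe problem, nonlinear capacity, Hausdorff dimension, gluing method}
\subjclass{53C21; 35J60}

\begin{abstract}
Let $(M^n,g_0)$ be a closed Riemannian manifold, let $2\le 2k<n$, and let $X\subset M$ be a nonempty closed set without isolated points. We prove that $M\setminus X$ carries a complete $k$-admissible conformal metric with constant $\sigma_k$-curvature if and only if it carries some complete $k$-admissible conformal metric. We characterize these sets by the vanishing of a nonlinear capacity. No regularity of $X$, condition on the Weyl tensor or nondegeneracy is assumed. In an admissible conformal class we show that the problem is solvable whenever $\dim_{\mathcal H}X<n/2-Ck^2\sqrt n$. For fixed $k\ge2$ the order $\sqrt n$ is optimal.
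\end{abstract}
\maketitle

\section{Introduction}

By the work of Yamabe, Trudinger, Aubin and Schoen (see \cite{LP}), every conformal class on a closed manifold contains a metric of constant scalar curvature. Viaclovsky \cite{V} proposed a fully nonlinear version of this problem. It concerns the Schouten tensor
$$A_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big)$$
and the elementary symmetric functions $\sigma_k(A_g)$ of its eigenvalues. A metric is called $k$-admissible if $\sigma_1(A_g),\dots,\sigma_k(A_g)>0$. At such metrics the equation $\sigma_k(A_g)=$ constant is elliptic for the conformal factor. In the singular $\sigma_k$-Yamabe problem one removes a closed set $X$ from a closed manifold $(M,g_0)$ and looks for a complete conformal solution on $M\setminus X$. We study the positive case, where the solution is $k$-admissible, and ask which sets $X$ can occur.

For $k=1$ and $M=\mathbb S^n$, Schoen and Yau \cite{SY} showed that $\dim_{\mathcal H}X\le(n-2)/2$ is necessary. Solutions were constructed for finite sets by Schoen \cite{Sc} and for submanifolds by Mazzeo and Pacard \cite{MP}. Recently Li and Zhang \cite{LZ} treated every closed subset of $\mathbb S^n$ with at least two points and dimension less than $(n-2)/2$. For negative and for zero scalar curvature on domains of $\mathbb S^n$ there are capacity criteria, due to Labutin \cite{La} and Karakhanyan \cite{Ka}.

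Much less is known for $k\ge2$. On the sphere, Chang, Hang and Yang \cite{CHgY} and Gonz\'alez \cite{Go} proved the bound $\dim_{\mathcal H}X\le(n-2k)/2$. Solutions with finitely many singular points were found by Mazzieri and Ndiaye \cite{MN} and by Mazzieri and Segatti \cite{MS} in the conformally flat case. Silva Santos \cite{SS} found such solutions for $k=2$ on nondegenerate manifolds whose Weyl tensor vanishes to high order at the points. For $k=2$, Espinal and Gonz\'alez \cite{EG} constructed solutions by gluing along submanifolds of dimension less than $(n-\sqrt n-2)/2$. In the other direction, the main theorem of \cite{LLM} gives the following.

\begin{theorem}[Li--Liu--Ma \cite{LLM}]\label{LLM}
Let $2\le k<n/2$. If the problem is solvable for a closed smooth submanifold $X\subset\mathbb S^n$, then $\dim X\le(n-\sqrt n-2)/2$.
\end{theorem}

Apart from limit sets of Kleinian groups, where a solution is lifted from a compact quotient, the constructions we know for $k\ge2$ require $X$ to be finite or smooth. Our main result solves the problem for all perfect sets, that is, all closed sets without isolated points.

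\medskip
\noindent{\bf Main Theorem:} {\it Let $(M^n,g_0)$ be a closed connected Riemannian manifold, let $2\le2k<n$, and let $X\subsetneq M$ be a nonempty closed set without isolated points. The following are equivalent.
\begin{enumerate}
\item $M\setminus X$ has a complete $k$-admissible metric conformal to $g_0$ with constant $\sigma_k$-curvature.
\item $M\setminus X$ has a complete $k$-admissible metric conformal to $g_0$.
\item $g_0$ is conformal to a $k$-admissible metric on $M$, and $M\setminus X$ has a complete conformal metric with $\sigma_1,\dots,\sigma_k\ge0$.
\item $g_0$ is conformal to a $k$-admissible metric on $M$, and $\Capk(X)=0$.
\end{enumerate}}
\medskip

The capacity measures the cost of making all paths to $X$ long.

\begin{definition}
For a compact set $X\subset M$, $\Capk(X)$ is the infimum of $\int_Mw\,dv_{g_0}$ over all smooth positive functions $w$ on $M$ such that $w^{\frac{4k}{n-2k}}g_0$ has $\sigma_1,\dots,\sigma_k\ge0$ and
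$$\ell_w(x):=\sum_{j\ge0}2^{-j}\inf_{B(x,2^{-j})}w^{\frac{2k}{n-2k}}\ge1\quad\mbox{for all }x\in X.$$
\end{definition}

Its vanishing depends only on the conformal class, and it passes to compact subsets and to compact countable unions. Our second result verifies this condition explicitly.

\begin{theorem}\label{dim}
There is an absolute constant $C_*$ with the following property. Let $g_0$ be $k$-admissible, $2\le2k<n$, and let $X\subset M$ be compact. Suppose that either
\begin{enumerate}
\item[(a)] $\displaystyle\dim_{\mathcal H}X<\max\Big\{\frac{n-2k}{2k},\ \frac n2-C_*k^2\sqrt n\Big\}$, or
\item[(b)] $X$ is covered by countably many smooth submanifolds, each of a dimension $l$ for which $\mathbb S^{n-l-1}\times\mathbb H^{l+1}$ is $k$-admissible.
\end{enumerate}
Then $\Capk(X)=0$. In particular, if $X$ is nonempty and perfect, the singular $\sigma_k$-Yamabe problem on $M\setminus X$ is solvable.
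\end{theorem}

By Theorem \ref{LLM}, for $k\ge2$ the threshold in (a) cannot exceed $n/2-\sqrt n/2$. So for fixed $k$ it is optimal up to the coefficient of $\sqrt n$. We do not treat sets with isolated points, and the Main Theorem can fail for them. Indeed, $(1+|z|^2)^{-1}|dz|^2$ is complete and admissible on $\mathbb R^n$, which has no complete solution by the Liouville theorem of \cite{LL}.

We glue in infinitely many small cylinders, each with both ends at points of $X$. These are the dipoles of Mazzeo, Pollack and Uhlenbeck \cite{MPU}. As in \cite{LZ}, singular points are added in generations, and each generation lengthens every path to $X$ by a fixed amount. For $k=1$ the interactions are controlled by Newtonian potentials. Here the equation is fully nonlinear and degenerates between the dipoles, so we use the nonlinear inverse $T$ of the curvature operator, which is monotone and subadditive. The underlying superposition property is modelled on a computation of Nayatani \cite{Na}; see \cite{LN} for Green's functions of these operators. The new ingredients are two estimates for $T$, a greedy rule for placing the dipoles, a fixed point scheme that linearizes only at the cylinder, and a penalized version of Nayatani's metric.

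The paper is organized as follows. In Section 2 we study $T$ and prove that (4) is necessary. Section 3 treats a single dipole. In Section 4 we prove the potential estimates and choose one generation of dipoles. In Section 5 we glue all generations and prove the Main Theorem. Theorem \ref{dim} is proved in Section 6.

\section{Preliminaries}

\subsection{Notation}
Except in the first two steps of the proof of Proposition \ref{nec}, $g_0$ is $k$-admissible. We scale it to have diameter less than $1$. We write $d_x=d(x,\cdot)$, $r_j=2^{-j}$ and
$$\delta=\frac{n-2k}{2k},\qquad p=1+\frac2\delta,\qquad g_v=v^{2/\delta}g_0,$$
$$m_v(x,r)=\inf_{B(x,r)}v,\qquad a_v(x,r)=r\,m_v(x,r)^{1/\delta},\qquad \ell_v(x)=\sum_{j\ge0}a_v(x,r_j).$$
Unless stated otherwise, $c$ and $C$ are positive constants depending only on $(M,g_0)$ and $k$. We fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$.

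\subsection{The constant $\sigma_k$-curvature equation}
Let $\Gamma$ be the open convex cone of symmetric matrices with $\sigma_1,\dots,\sigma_k>0$. Its closure contains the nonnegative matrices. Let $f$ be the multiple of $\sigma_k^{1/k}$ that equals $1/\delta$ on the Schouten tensor of the unit cylinder $\mathbb R\times\mathbb S^{n-1}$. It is concave and homogeneous of degree one. For $A\in\Gamma$ the matrix $F=Df(A)$ is positive definite, $\langle F,A\rangle=f(A)$, and $\langle F,B\rangle\ge f(B)$ for all $B\in\overline\Gamma$.

For a unit vector $e$ we have $\sigma_j(I-s\,e\otimes e)=\binom nj(1-sj/n)$. Hence
$$\tfrac12I-e\otimes e\in\Gamma,\qquad \mathcal Q(\xi):=\frac1{2\delta}\Big(|\xi|^2I-\frac nk\,\xi\otimes\xi\Big)\in\overline\Gamma .$$
If $\phi=-\delta^{-1}\log v$, then $A_{g_v}=\nabla^2\phi+d\phi\otimes d\phi-\frac12|d\phi|^2g_0+A_{g_0}$. We put
$$\cA(v):=\delta vA_{g_v}=-\nabla^2v-\frac{\mathcal Q(dv)}v+\delta vA_{g_0},\qquad \cL v:=f(\cA(v)),$$
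with eigenvalues taken with respect to $g_0$. We call $v$ admissible if $\cA(v)\in\Gamma$. The equation to be solved is
$$\cL v=v^p,$$
and conformal covariance reads $\cL_{g_U}V=U^{-p}\cL_{g_0}(UV)$.

Since $\mathcal Q$ is quadratic, for $v,z>0$ we have
\begin{equation}\label{super}
\cA(v+z)=\cA(v)+\cA(z)+\frac{vz}{v+z}\,\mathcal Q\Big(\frac{dv}v-\frac{dz}z\Big).
\end{equation}
Thus the class $\cS$ of smooth positive functions on $M$ with $\cA(v)\in\overline\Gamma$ is closed under sums. It also follows that the linearization $L_v$ of $\cL$ at an admissible function $v$ satisfies
\begin{equation}\label{lin}
L_vv=\cL v>0,\qquad L_vz\ge\cL z\quad\mbox{whenever }z>0,\ \cA(z)\in\overline\Gamma .
\end{equation}
In particular $L_v$ satisfies the maximum principle on every domain.

For a smooth function $\zeta$ we have $|\cA(\zeta^2)|\le C(\zeta^2+|\nabla\zeta|^2+|\zeta||\nabla^2\zeta|)$. We use this in two ways. First, if $v$ is admissible and $v/\zeta^2$ attains its minimum $t$ at $x$, then $\cA(v)\le t\cA(\zeta^2)$ at $x$, and so
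\begin{equation}\label{touch}
\cL v(x)\le Ct\sup|\cA(\zeta^2)|.
\end{equation}
Second, let $\psi$ be admissible near the support of a cutoff function $\eta$, and let $b\ge C\sup_{\{0<\eta<1\}}|\cA(\eta^2\psi)|$ be a positive constant. By \eqref{super}, $w=\eta^2\psi+b$ is admissible on $M$. It satisfies $\cL w\ge cb$ everywhere and $\cL w\ge\cL\psi$ in the interior of $\{\eta=1\}$. We call $w$ an {\it extension} of $\psi$.

If $v\in\cS$, then $v^{(n-2)/2\delta}$ is a supersolution of the conformal Laplacian. The weak Harnack inequality \cite[Theorem 8.18]{GT} and comparison with the Green's function give
\begin{equation}\label{wh}
\frac1{|B(x,r)|}\int_{B(x,r)}v^q\le C\,m_v(x,r)^q\quad\mbox{for } q=1\mbox{ and }q=1/\delta,
\end{equation}
\begin{equation}\label{doub}
m_v(x,r)\le C\big(1+d(x,y)/r\big)^{2\delta}v(y)\quad\mbox{for all }x,y\in M.
\end{equation}
Both inequalities pass to the class $\overline\cS$ of uniform limits of elements of $\cS$. In this class, \eqref{wh} gives $m_{\sum v_i}\le C\sum m_{v_i}$, with $C$ independent of the number of terms. By \eqref{doub}, $m_v$ takes comparable values on nearby balls of comparable radii.

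We also need the following local estimate; see \cite{GW} for an earlier version.

\begin{theorem}[Chen {\cite[Theorem 1(a)]{Ch}}]\label{chen}
Let $\phi$ be a smooth solution of
$$f(\nabla^2\phi+d\phi\otimes d\phi-\tfrac12|d\phi|^2g+S)=\Psi(x,\phi)>0$$
in a geodesic ball, with the argument of $f$ in $\Gamma$. Then $|d\phi|^2+|\nabla^2\phi|$ is bounded in the concentric half ball. The bound depends only on $n$, $k$, the radius, $\|g\|_{C^3}$, $\|S\|_{C^2}$, and the supremum along the solution of $\Psi$ and its derivatives up to order two.
\end{theorem}

If in addition $\phi$ is bounded and $\Psi\ge c>0$, the Evans--Krylov and Schauder estimates bound all higher derivatives.

\subsection{The nonlinear potential}
From now on $L$ denotes any operator $L_v$ with $v$ smooth and admissible on $M$. Its inverse $G_L$ has a positive integrable kernel. For a Borel function $h\ge0$ define
$$Th=\sup_LG_Lh.$$
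The operator $T$ is monotone, homogeneous and countably subadditive, and it commutes with increasing limits. It ignores null sets, and $|Th-Th'|\le T|h-h'|$. By \eqref{lin}, $T(\cL v)=v$ for every smooth admissible $v$ on $M$. Taking $v=1$ gives $c\le T1\le C$.

\begin{lemma}\label{exist}
Let $h(x,s)$ be a smooth function on $M\times(0,\infty)$ lying between two positive constants. Suppose $\partial_sh\le\kappa(x)$, where $\kappa\ge0$ is smooth and $\sup T\kappa<1$. Then $\cL v=h(x,v)$ has a smooth admissible solution on $M$.
\end{lemma}
\begin{proof}
We use the continuity method for $\cL v=th+(1-t)\cL1$, starting from $v=1$. The positive function $z=\sum_{i\ge0}(G_L\kappa)^iG_L1$ satisfies $(L-\kappa)z=1$, so the linearized operator is invertible. At a maximum of $v$ we have $\cL v\ge v\cL1$, and at a minimum $\cL v\le v\cL1$. This bounds $v$ from above and below, and Theorem \ref{chen} gives closedness.
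\end{proof}

Consequently $Th$ is smooth and admissible if $h$ is smooth and positive, and $Th\in\overline\cS$ if $h\ge0$ is continuous.

\begin{lemma}\label{T}
Let $x\in M$ and $0<r\le1$.
\begin{enumerate}
\item[(i)] Let $0<\gamma<2\delta$ and $\rho=(r^2+d_x^2)^{1/2}$. There is an admissible function $w_{x,r}$ with $\rho^{-\gamma}\le w_{x,r}\le C_\gamma\rho^{-\gamma}$, and $T(\rho^{-\gamma-2})\le C_\gamma\rho^{-\gamma}$. The same holds for $r=0$ on $M\setminus\{x\}$. In particular $T1_{B(x,r)}\le Cr^2$.
\item[(ii)] $T1_{B(x,2r)}\ge cr^2$ on $B(x,r)$.
\item[(iii)] If $h\ge0$ is lower semicontinuous and vanishes on $B(x,r)$, then
$$e^{-Cd_x/r}\,Th(x)\le Th\le e^{Cd_x/r}\,Th(x)\quad\mbox{on }\overline B(x,r/2).$$
\item[(iv)] If $h\ge0$ is lower semicontinuous and $Th(x)<\infty$, then on $B(x,r/4)$
$$|Th-Th(x)|\le C(d_x/r)^{1/2}\Big(Th(x)+r^2\sup_{B(x,r)}h\Big).$$
\item[(v)] Let $v\in\overline\cS$, and let $z$ be continuous on $\overline B(x,r)$ with $0\le z\le v$. Suppose that $z$ is $C^2$ and $Lz\le0$ on $B(x,r)\cap\{z>0\}$. Then $z(x)\le C\,m_v(x,r)$, with $C$ independent of $L$.
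\end{enumerate}
\end{lemma}
\begin{proof}
It is enough to consider $r$ below a fixed small radius. The other cases follow from these by covering and by \eqref{doub}.

(i) Put $\beta=\gamma/\delta\in(0,2)$. The Schouten tensor $A$ of $\rho^{-2\beta}g_0$ satisfies
\begin{align*}
\frac{\rho^2}\beta A&=I-\frac{d_x^2}{\rho^2}\Big((2-\beta)\nabla d_x\otimes\nabla d_x+\frac\beta2I\Big)+O(\rho^2)\\
&\ge(2-\beta)\big(\tfrac12I-\nabla d_x\otimes\nabla d_x\big)+O(\rho^2).
\end{align*}
So $\rho^{-\gamma}$ is admissible in a fixed ball, with $\cL\rho^{-\gamma}\ge c\rho^{-\gamma-2}$. Let $w_{x,r}$ be an extension. The bound for $T$ when $r=0$ follows by monotone convergence.

(ii) Let $v=Th$, where $h\ge1_{B(x,2r)}$ is smooth and positive. Apply \eqref{touch} with $\zeta$ equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$. This gives $v\ge cr^2$ on $B(x,r)$. Only $h\ge1$ on $\supp\zeta$ was used, so we may take instead $h\le1_{B(x,2r)}+\epsilon$ and let $\epsilon\to0$.

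(iii) By monotone convergence we may assume that $h$ is smooth. The function $v=T(h+\epsilon)$ is at least $c\epsilon$. In $B(x,r)$ it solves the equation of Theorem \ref{chen} with $\Psi=\epsilon e^{\delta\phi}/\delta\le C$. Rescaling the ball gives $|\nabla\log v|\le C/r$ on $B(x,r/2)$. Now let $\epsilon\to0$.

(iv) Given $y$, put $s=(r\,d(x,y))^{1/2}$. Apply (i) to the part of $h$ in $\overline B(x,s)$ and (iii) to the rest.

(v) By approximation from above we may assume $v\in\cS$. Let $\eta$ be a cutoff that vanishes on $B(x,r/2)$ and equals $1$ outside $B(x,3r/4)$. By Lemma \ref{exist} we can solve
$$\cL w=\epsilon+N\eta\,\chi(w/v).$$
On $\{w>3v\}$ we have $\cL w=\epsilon$, so the maximum principle gives $w\le3v+\epsilon T1$. Choose $\zeta$ supported in $\{\eta=1\}$ with $\zeta^2\le v$, and with $\zeta^2=v$ on $\partial B(x,r)$. If $\min w/\zeta^2<1$, then \eqref{touch} gives $N\le C\sup|\cA(\zeta^2)|$. So for large $N$ we have $w\ge v\ge z$ on $\partial B(x,r)$, and hence $w\ge z$ in the ball by \eqref{lin}. The gradient estimate in the proof of (iii) applies to $w$. Therefore
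$$z(x)\le C\,m_w(x,r/4)\le C\,m_v(x,r)+C\epsilon,$$
and we let $\epsilon\to0$.
\end{proof}

\subsection{Sets of zero capacity}\label{zero}
For $w\in\cS$ the function $\ell_w$ is continuous, $\ell_w\le2w^{1/\delta}$, and $\ell_{tw}=t^{1/\delta}\ell_w$. By \eqref{wh}, $\int w$ and $\min w$ are comparable. Hence, if $\Capk(X)=0$, there are $w\in\cS$ with $\int w$ arbitrarily small and with $\ell_w$ and $w$ arbitrarily large on $X$. In particular $X$ has measure zero.

A compact set covered by countably many compact sets $X_i$ of zero capacity has zero capacity. To see this, take $w_i$ with $\ell_{w_i}>1$ on $X_i$ and $\int w_i<2^{-i}\epsilon$, and add finitely many of them.

\begin{proposition}\label{nec}
In the Main Theorem, $(2)\Rightarrow(3)\Rightarrow(4)$.
\end{proposition}
\begin{proof}
Let $g=g_w$ be complete on $M\setminus X$, with $\cA(w)\in\overline\Gamma$.

{\it Step 1: $w\to\infty$ at $X$.} This is known \cite{CHgY,MQ}, and we recall the argument. Write $g_0=\zeta^{4/(n-2)}g$ and $c_n=\frac{n-2}{4(n-1)}$. Then $R_g\ge0$ and
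$$-\Delta_g\zeta+c_nR_g\zeta\le C\zeta^{\frac{n+2}{n-2}}.$$
The Sobolev inequality of $(M,g_0)$ gives $\|\varphi\|^2_{L^{2n/(n-2)}(g)}\le C\int(|\nabla\varphi|_g^2+c_nR_g\varphi^2)\,dv_g$ when $\varphi$ has compact support of small $g_0$-volume. As $x\to X$, the unit $g$-ball about $x$ leaves every compact subset of $M\setminus X$. So its $g_0$-volume, which is the integral of $\zeta^{2n/(n-2)}dv_g$ over the ball, tends to zero. Moser iteration on this ball gives $\zeta(x)\to0$.

{\it Step 2: $(2)\Rightarrow(3)$.} Here $w$ is admissible. Let $t_*$ be the infimum of the numbers $t$ for which some smooth $v>0$ on $M$ has $\cA_t(v):=\cA(v)+\delta tvg_0\in\Gamma$. We must show that $t_*<0$, so suppose that $t_*\ge0$.

For $t\in(t_*,t_*+1]$ we solve $f(\cA_t(v))=1$ as in Lemma \ref{exist}, with such a function in place of the constant $1$. Evaluating at a minimum gives $v\ge c$. Theorem \ref{chen} then bounds $\nabla\log v$ and $\nabla^2\log v$ uniformly in $t$. By Step 1, $w/v$ attains its minimum in a fixed compact subset of $M\setminus X$. At that point $\cA_t(v)/v\ge\cA(w)/w$, and so $1/v\ge\cL w/w\ge c$. Thus $v\le C$ on $M$, and $\cA_t(v)$ stays in a compact subset of $\Gamma$ independent of $t$. Hence $t$ can be decreased by a fixed amount, which contradicts the definition of $t_*$.

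{\it Step 3: $(3)\Rightarrow(4)$.} Put $w=\infty$ on $X$. Let $\Theta$ be smooth and concave, with $\Theta(s)=s$ for $s\le0$ and $\Theta$ constant for $s\ge1$. By Step 1 the functions $w_N=N\exp\Theta(\log(w/N))$ are smooth on $M$, and they increase to $w$. With $\phi=-\delta^{-1}\log w$, the Schouten tensor of $g_{w_N}$ is
$$\Theta'A_g+(1-\Theta')A_{g_0}-\delta\Theta''d\phi\otimes d\phi+\Theta'(1-\Theta')\big(\tfrac12|d\phi|^2g_0-d\phi\otimes d\phi\big).$$
Hence $w_N\in\cS$. By \eqref{wh}, $\int w_N\le C\min w$ and $\int w_N^{1/\delta}d_x^{1-n}\le C\ell_{w_N}(x)$.

If $\ell_{w_N}(x)$ stayed bounded for some $x\in X$, then $w^{1/\delta}$ would be integrable along almost every short geodesic from $x$. Such a geodesic contains a curve of finite $g$-length in $M\setminus X$ ending on $X$, against completeness. So $\ell_{w_N}\to\infty$ on $X$, uniformly by monotonicity and compactness. Rescaling $w_N$ gives $\Capk(X)=0$.
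\end{proof}

\section{Interior Analysis}

\subsection{Analysis on the cylinder}
Let $t$ be the axial variable on $\mathbb R\times\mathbb S^{n-1}$. Write $V=\overline V+V^\perp$, where $\overline V(t)$ is the spherical mean of $V$. Put $\theta=\min\{\delta/4,1/2\}$ and $\|V\|_{j,\theta}=\|(\cosh t)^\theta V\|_{C^{j,1/4}}$. Define
$$\mathcal V=\{V:\|\overline V-1\|_{C^{2,1/4}}\le\varepsilon,\ \|V^\perp\|_{2,\theta}\le\varepsilon\},\qquad \mathcal E=\{e:\|e\|_{0,\theta}\le\varepsilon^2\}.$$
We give these convex sets the topologies of $C^2_{loc}$ and $C^0_{loc}$ respectively, in which they are compact. For small $\varepsilon$, $\cA_{cyl}(V)$ lies in a fixed compact subset of $\Gamma$ for all $V\in\mathcal V$, and $3/4\le\cL_{cyl}V\le5/4$.

\begin{lemma}\label{cyl}
For small $\varepsilon$ there is a continuous map $S:\mathcal V\times\mathcal E\to\mathcal V$ such that $S(V,e)=V$ implies $\cL_{cyl}V=V^p+e$.
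\end{lemma}
\begin{proof}
Let $\mathcal N(V)=\cL_{cyl}V-V^p$. Its linearization at $1$ is $J=-a\partial_t^2-b\Delta_{\mathbb S^{n-1}}-2/\delta$, with $a,b>0$. By Euler's identity, $\cL_{cyl}1=1$ reads $(n-1)b-a=2/\delta$. So on each nonconstant spherical harmonic $J$ acts as $a(-\partial_t^2+\nu^2)$ with $\nu\ge1$. Since $\theta<1$, $J$ is an isomorphism between the weighted spaces of functions with zero spherical means.

For a function $Z=Z(t)$,
$$(\cL_{cyl}Z)^k=Z^{1-k}(Z^2-\delta^{-2}\dot Z^2)^{k-1}(Z-\delta^{-2}\ddot Z).$$
The equation $\mathcal N(Z)=0$ of the Delaunay-type solutions therefore has the first integral \cite{CHnY}
$$\mathcal H(Z,\dot Z)=(Z^2-\delta^{-2}\dot Z^2)^k-\tfrac{n-2k}nZ^{\frac{2kn}{n-2k}},$$
which has a nondegenerate maximum at $(1,0)$. Suppose $\mathcal N(Z)=\psi(t)$, $Z(0)=1$ and $\dot Z(0)=0$. While $D=\mathcal H(1,0)-\mathcal H(Z,\dot Z)$ is small, it is comparable to $(Z-1)^2+\dot Z^2$ and satisfies $|\dot D|\le C|\psi|\sqrt D$. Hence, if $\|\psi\|_{0,\theta}$ is small, $Z$ exists for all $t$ and $\|Z-1\|_{C^{2,1/4}}\le C\|\psi\|_{0,\theta}$.

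For $V\in\mathcal V$ put
$$Q=\mathcal N(V)-\mathcal N(\overline V)-JV^\perp=\int_0^1\big(D\mathcal N(\overline V+sV^\perp)-J\big)V^\perp ds,$$
so that $\|Q\|_{0,\theta}\le C\varepsilon^2$. Define $S(V,e)=Z+J^{-1}(e-Q)^\perp$, where $Z$ is the solution above with $\psi=\overline e-\overline Q$. This lies in $\mathcal V$ once $C\varepsilon^2\le\varepsilon$. Both problems defining $S$ have unique solutions, so $S$ has closed graph, and it is continuous by compactness. If $S(V,e)=V$, then $\mathcal N(V)=\mathcal N(\overline V)+JV^\perp+Q=e$.
\end{proof}

We fix such an $\varepsilon$.

\subsection{Dipoles}\label{dip}
Let $K\ge10$, and let $P=\{x,y\}\subset M$, where $\lambda=d(x,y)>0$ is small depending on $K$. Take Fermi coordinates $z$ along the geodesic through $x$ and $y$, with $x=0$ and $y=\lambda e_1$. Define
$$U=\Big(\frac\lambda{|z|\,|z-\lambda e_1|}\Big)^\delta.$$
Then $U^{2/\delta}|dz|^2$ is the unit cylinder minus a point, with $t=\log(|z-\lambda e_1|/|z|)$. The quantity $e^{|t|}$ is comparable to $1+\lambda/d_P$, where $d_P=\min\{d_x,d_y\}$.

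The tensor $g_0-|dz|^2$ vanishes at both poles $x$ and $y$. So on $B(x,K\lambda)$ the metric $U^{2/\delta}g_0$ differs from the cylinder metric by $O_K(\lambda e^{-|t|})$, together with its derivatives. Hence, for $V\in\mathcal V$, the function $UV$ is admissible there, and $H=\cL(UV)$ satisfies
\begin{equation}\label{H}
U^{-p}H-\cL_{cyl}V=O_K(\lambda e^{-|t|})\ \mbox{ in }C^{0,1/4},\qquad \tfrac12U^p\le H\le2U^p.
\end{equation}

\begin{lemma}\label{comp}
Let $B=B(x,K\lambda/2)$, and let $h\ge0$ be lower semicontinuous on $M$. Then in $B\setminus P$
$$|Th-UV|\le\sup_{\partial B}(Th+UV)+T(1_B|h-H|).$$
\end{lemma}
\begin{proof}
Let $b$ be the supremum on the right. For any $L$ and any continuous $h_1$ with $0\le h_1\le h$, consider
$$G_Lh_1-G_L\big(1_B(h_1-H)_+\big)-b-UV.$$
By \eqref{lin} it is a $W^{2,n}_{loc}$ subsolution of $L$ in $B\setminus P$. It is nonpositive on $\partial B$ and near $P$, hence in all of $B\setminus P$. This gives the upper bound for $Th$.

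For the lower bound, let $w=w_{x,0}+w_{y,0}$, with an exponent in $(\delta,2\delta)$. The set $D=\{UV>b+\epsilon w\}\cap B$ has compact closure in $B\setminus P$. Choose a smooth positive function $h_1\le1_BH+\epsilon$ with $h_1\ge H$ on $D$. The maximum principle for $L_{UV}$ on $D$ gives $UV\le Th_1+b+\epsilon w$. Letting $\epsilon\to0$ we obtain
$$UV\le T(1_BH)+b\le Th+T(1_B|h-H|)+b.\qedhere$$
\end{proof}

\section{Exterior Analysis}

\subsection{Estimates for the potential}

\begin{lemma}\label{thin}
For $w\in\cS$ we have $T1_{\{w>1\}}\le o(1)\min\{1,w\}$ uniformly on $M$, as $\min w\to0$.
\end{lemma}
\begin{proof}
Let $z=T1_{\{w>1\}}$. The maximum principle on $\{w<1\}$, applied for each $L$, gives $z\le(\sup z)w$. Hence $\int z\le C\min w$. By Lemma \ref{T}(iv), $z$ is uniformly H\"older continuous. Therefore $\sup z\to0$.
\end{proof}

The next estimate shows that a potential with bounded lengths is small if its source lies close to a set of zero capacity.

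\begin{proposition}\label{cost}
Let $h\ge0$ be smooth, $v=Th$ and $w\in\cS$. If $\min v>2\min w$, then
$$\min_{\supp h}\ell_w\le C\max_M\ell_v.$$
\end{proposition}
\begin{proof}
Let $x_0$ be a minimum point of $w$. Choose $L$ so that $z=G_Lh\le v$ satisfies $z(x_0)>2w(x_0)$. After multiplying $w$ by a constant close to $1$, we may assume that $\Omega=\{z>w\}$ has smooth, possibly empty, boundary. For a Lipschitz function $\varphi$, solve
$$Lz_\varphi=\varphi h\ \mbox{ in }\Omega,\qquad z_\varphi=\varphi z\ \mbox{ on }\partial\Omega.$$
The positive functional $\varphi\mapsto z_\varphi(x_0)$ is a measure $\nu$ of total mass $z(x_0)$. If $0\le\varphi\le1$ and $\varphi=0$ on $\supp h$, then $z_\varphi\le w$ by the maximum principle. Hence $\nu(\supp h)\ge\nu(M)/2$.

Fix $r=r_j$ and a small $\epsilon>0$. Call a point $y$ {\it light} if $m_v(y,r)\le\epsilon\,m_w(y,r)$. We claim that
\begin{equation}\label{light}
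\nu(B(y,r))\le C\epsilon\,\nu(B(y,5r))\quad\mbox{for every light }y.
\end{equation}
If $d(x_0,y)\le5r$, then $m_w(y,r)\le Cw(x_0)\le C\,m_v(y,r)$. So for small $\epsilon$ a light point has $d(x_0,y)>5r$.

Take cutoffs $\varphi$ and $\psi$ equal to $1$ on $B(y,r)$ and $B(y,4r)$, and vanishing outside $B(y,2r)$ and $B(y,5r)$, respectively. Let $x\in\Omega$ with $d(x,y)=3r$. The functions $z_\varphi$ and $z_{1-\psi}$, extended by zero, satisfy the hypotheses of Lemma \ref{T}(v) in $B(x,r)$. So their values at $x$ are at most
$$C\,m_v(x,r)\le C\epsilon\,w(x)\le C\epsilon\,z(x).$$
Thus $z_\psi(x)\ge z(x)/2$, and $z_\varphi(x)\le C\epsilon\,z_\psi(x)$. The maximum principle in $\Omega\cap\{d_y>3r\}$ gives the same inequality at $x_0$. This proves \eqref{light}.

Now let $y$ run over a maximal $r$-separated set. Using \eqref{doub}, \eqref{light} and the bounded overlap of the balls $B(y,5r)$, we get
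\begin{align*}
\int a_w(\cdot,r)\,d\nu&\le C\sum_ya_w(y,r)\,\nu(B(y,r))\\
&\le C\epsilon\int a_w(\cdot,r)\,d\nu+C\epsilon^{-1/\delta}\int a_v(\cdot,r)\,d\nu .
\end{align*}
Fix $\epsilon$ so that the first term can be absorbed, and sum over $j$. This gives $\int\ell_w\,d\nu\le C\int\ell_v\,d\nu$, and the result follows.
\end{proof}

The second estimate is a fully nonlinear version of an inequality that plays a central role in the work of Kalton and Verbitsky \cite{KV}.

\begin{proposition}\label{KV}
For $v\in\cS$ and every Borel set $E\subset M$,
$$T(1_Ev^p)\le C\big(\sup_E\ell_v\big)\big(\sup_M\ell_v\big)\,v.$$
\end{proposition}
\begin{proof}
Let $C'\ge1$ be the constant of Lemma \ref{T}(v). Let $E_j$ be the set of points $x\in E$ for which $j$ is the largest index with $v(x)>2C'm_v(x,r_j)$. By \eqref{doub}, $v(x)\le C\,m_v(x,r_j)$ on $E_j$. On the rest of $E$ we have $v\le2C'\min v$. The potential of $v^p$ restricted to that set is at most $C(\min v)^p\le C\,a_v(\cdot,1)^2v$, which is enough because $a_v(\cdot,1)$ is constant.

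Fix $L$ and put $\mu=Lv\ge0$. Let $y$ belong to a maximal $r_j$-separated subset of $E_j$, and put $E'=E_j\cap B(y,r_j)$. Let $\varphi_{y,j}$ be a cutoff equal to $1$ on $B(y,2r_j)$ and vanishing outside $B(y,3r_j)$. By Lemma \ref{T}(v), $G_L((1-\varphi_{y,j})\mu)\le v/2$ on $E'$. Hence $G_L(\varphi_{y,j}\mu)\ge m_v(y,r_j)/2$ on $\overline{E'}$. On the other hand, by Lemma \ref{T}(i),
$$G_L(1_{E'}v^p)\le Cr_j^2\,m_v(y,r_j)^p=C\,a_v(y,r_j)^2\,m_v(y,r_j).$$
The maximum principle in $M\setminus\overline{E'}$ now gives
$$G_L(1_{E'}v^p)\le C\,a_v(y,r_j)^2\,G_L(\varphi_{y,j}\mu)\quad\mbox{on }M.$$
Finally, $\sum_{y,j}a_v(y,r_j)^2\varphi_{y,j}\le C(\sup_E\ell_v)\,\ell_v$ and $G_L\mu=v$. We sum over $y$ and $j$ and take the supremum over $L$.
\end{proof}

\subsection{One generation of dipoles}
Let $R$ be a large parameter. In the rest of this section and in Section 5 we put
$$K=R^{2+1/\delta},\qquad \gamma=\frac{2\delta+3}p\in(\delta,2\delta),\qquad \alpha=\frac\gamma\delta-1=\frac{\delta+1}{\delta+2}>\frac12.$$
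The constants $c$ and $C$ do not depend on $R$. To a pair of poles $(x_i,y_i)$ at distance $\lambda_i$ we associate the function $U_i$ of Section \ref{dip}, the ball $B_i=B(x_i,K\lambda_i/2)$, and the functions
$$\varrho_i=d_{x_i}/\lambda_i,\qquad h_i=\lambda_i^{-\delta-2}\chi(\varrho_i).$$
By Lemma \ref{T}(i),(ii) and \eqref{doub},
\begin{equation}\label{hi}
c\lambda_i^{-\delta}(1+\varrho_i)^{-2\delta}\le Th_i\le C\lambda_i^{-\delta}(1+\varrho_i)^{-\gamma}.
\end{equation}
Therefore $a_{Th_i}(x,r)\le Cr\lambda_i^\alpha(\lambda_i+r+d(x,x_i))^{-1-\alpha}$, and in particular
\begin{equation}\label{ai}
a_{Th_i}(x,r)\le C(\lambda_i/r)^\alpha,\qquad \ell_{Th_i}\le C(1+\varrho_i)^{-\alpha}.
\end{equation}

\begin{proposition}\label{gen}
There is a constant $C_0$ such that the following holds for all large $R$. Let $X$ be a perfect set with $\Capk(X)=0$, and let $Y\subset X$ be compact and nonempty. For every small $\lambda>0$ there are finitely many pairs $(x_i,y_i)\in Y\times X$, with $0<\lambda_i\le\lambda$ and with the balls $B(x_i,K\lambda_i)$ disjoint, and a continuous function $u:M\to(0,\infty]$, finite away from the poles, with these properties. Here $\underline v=T(\sum h_i)$.
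\begin{enumerate}
\item[(a)] $C_0^{-1}U_i\le u\le C_0U_i(1+\varrho_i)^{2\delta-\gamma}+C_0(K\lambda_i)^{-\delta}$ on $\overline{B_i}$.
\item[(b)] $T(u^p)\le C_0u$ and $T(1_Eu^p)\le C_0R^{-1/2}u$, where $E=\bigcap_i\{\varrho_i\ge R/2\}$.
\item[(c)] $\ell_{\underline v}\ge c_R$ on $Y$, where $c_R>0$ does not depend on $Y$ or $\lambda$.
\item[(d)] As $\lambda\to0$, we have $\min\underline v\to0$, and $u\to0$ locally uniformly in $M\setminus Y$. Moreover $T1_{\{u>\epsilon\}}\le o(1)\min\{1,u\}$ for each fixed $\epsilon>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\it Step 1: the candidates.} For $x\in Y$ let $y(x)$ be a point of $X\cap\overline B(x,\lambda)$ farthest from $x$. Since $X$ is perfect, $\lambda(x)=d(x,y(x))>0$. By Vitali's lemma there are finitely many points $x_i\in Y$ such that, with $y_i=y(x_i)$ and $\lambda_i=\lambda(x_i)$, the balls $B(x_i,K\lambda_i)$ are disjoint and the balls $B(x_i,3K\lambda_i)$ cover $Y$. For $i\ne j$ we have $d(x_i,x_j)>\lambda$, since otherwise $d(x_i,x_j)\le\lambda_i$ by the choice of $y_i$.

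{\it Step 2: the selection.} For $v\in\overline\cS$ put
$$b_v(x,r)=r^{-n}\int_Ma_v(y,r)\,e^{-d(x,y)/r}dy,\qquad \tilde\ell_v(x)=\sum_{j\ge0}b_v(x,r_j).$$
By \eqref{doub}, $b_v$ is comparable to $a_v$. If $v\le v'$ and $d(x,x')\le r$, then
\begin{equation}\label{incr}
0\le b_{v'}(x,r)-b_v(x,r)\le3\big(b_{v'}(x',r)-b_v(x',r)\big).
\end{equation}

We select candidates one at a time. At step $t=0,1,\dots$, let $v_t=T(\sum h_i)$, where the sum is over the indices selected before that step. Let $\mu_t$ be the minimum of $\tilde\ell_{v_t}(x_i)$ over the remaining indices. If $\mu_t\le1/K$, we select an index attaining this minimum. Otherwise, or if no index remains, we stop. The selected pairs are the pairs in the statement.

To prove (c), let $x\in B(x_i,3K\lambda_i)$. If $i$ was selected, \eqref{hi} gives $\ell_{\underline v}(x)\ge c_R$. If not, then $\ell_{\underline v}(x_i)\ge c/K$, and the source of $\underline v$ vanishes in $B(x_i,K\lambda_i)$. By Lemma \ref{T}(iii), the radii $r_j\ge\lambda_i$ account for a fixed fraction of $\ell_{\underline v}(x_i)$. For these radii, \eqref{doub} gives $a_{\underline v}(x,r_j)\ge cK^{-2}a_{\underline v}(x_i,r_j)$. This proves (c).

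{\it Step 3: the lengths stay small.} Fix $x\in M$. Let $J_j$ be the set of selected indices $i$ with $K\lambda_i\le d(x,x_i)\le r_j$, and put $Z_j=T(\sum_{J_j}h_i)$. The set $J_0$ omits at most one selected index. We claim that
\begin{equation}\label{len}
\ell_{Z_0}(x)\le CK^{-1/2}.
\end{equation}
Let $J_0\supset\dots\supset J_N$ be the nonempty sets among the $J_j$. Let $i_j$ be the element of $J_j$ that was selected last, and let $t_j$ be the step at which this happened. Then $t_0\ge\dots\ge t_N$ and $Z_j\le v_{t_j}+Th_{i_j}$.

Put $S_j(t)=\sum_{l\le j}b_{v_t}(x,r_l)$. The index $i_j$ attains the minimum at step $t_j$, and it was still available at step $t_{j+1}$. So \eqref{incr}, with $x'=x_{i_j}$, gives
$$S_j(t_j)-S_j(t_{j+1})\le3(\mu_{t_j}-\mu_{t_{j+1}})\quad(j<N),\qquad S_N(t_N)\le3\mu_{t_N}.$$
Adding these inequalities, we find
$$\sum_{j\le N}b_{v_{t_j}}(x,r_j)=S_N(t_N)+\sum_{j<N}\big(S_j(t_j)-S_j(t_{j+1})\big)\le\frac3K .$$

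Next, $\lambda_{i_j}\le\min\{\lambda,r_j/K\}$. So the terms with $r_j>\lambda/2$ contribute at most $CK^{-\alpha}\log K$ to $\sum_j(\lambda_{i_j}/r_j)^\alpha$. For $r_j\le\lambda/2$ the set $J_j$ is one and the same singleton, so these terms form a geometric series with sum at most $CK^{-\alpha}$. Together with \eqref{ai}, this gives
\begin{equation}\label{own}
\sum_ja_{Z_j}(x,r_j)\le CK^{-1/2}.
\end{equation}

The source of $z_j=T(\sum_{J_j\setminus J_{j+1}}h_i)\le Z_j$ vanishes in $B(x,r_j/4)$. Hence $z_j(x)\le C\,m_{Z_j}(x,r_j)$ by Lemma \ref{T}(iii). Since $Z_0\le Z_l+\sum_{j<l}z_j$, we obtain $m_{Z_0}(x,r_l)\le C\sum_{j\le l}m_{Z_j}(x,r_j)$. Therefore
$$a_{Z_0}(x,r_l)\le C\sum_{j\le l}2^{(j-l)/2}a_{Z_j}(x,r_j).$$
Summing over $l$ and using \eqref{own} proves \eqref{len}.

{\it Step 4: the function $u$.} Put
$$v=T\Big(\lambda+\sum h_i\Big),\qquad \psi_i=\chi(\varrho_i)\big(d_{x_i}^{-\delta}+d_{y_i}^{-\delta}\big),\qquad u=v+\sum\psi_i.$$
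Then $v\in\cS$ and $\underline v\le v\le\underline v+C\lambda$. By \eqref{len} and \eqref{ai}, we have $\ell_v\le C$ on $M$ and $\ell_v\le CR^{-1/2}$ on $E$. Taking $x=x_i$ in \eqref{len} and using Lemma \ref{T}(iii), we get $v\le Th_i+C(K\lambda_i)^{-\delta}$ on $\overline{B_i}$. With \eqref{hi} this gives (a).

By Proposition \ref{KV}, to prove (b) it remains to show that $T(\sum\psi_i^p)\le Cu$. Fix $L$ and put $\mu=Lv$. Let $\varphi_i$ be a cutoff equal to $1$ on $B_i$ and supported in $B(x_i,K\lambda_i)$. Since $\ell_v\le C$, Lemma \ref{T}(v) gives $G_L((1-\varphi_i)\mu)\le C(K\lambda_i)^{-\delta}$ on $\{\varrho_i=3\}$. By \eqref{hi}, $G_L(\varphi_i\mu)\ge c\lambda_i^{-\delta}$ there if $R$ is large. Also $G_L(\psi_i^p)\le C(d_{x_i}^{-\delta}+d_{y_i}^{-\delta})$ by Lemma \ref{T}(i). The maximum principle in $\{\varrho_i>3\}$ gives
$$G_L(\psi_i^p)\le C\,G_L(\varphi_i\mu)+Cu\,1_{\{\varrho_i\le3\}}.$$
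Summing over $i$ completes the proof of (b).

For (d), take $w\in\cS$ with $\min w$ as small as we like and with $\ell_w$ as large as we like on a neighborhood of $X$. For small $\lambda$ this neighborhood contains $\supp\sum h_i$. Since $\ell_{\underline v}\le C$, Proposition \ref{cost} forces $\min\underline v\le2\min w$. So $\min\underline v\to0$. By Lemma \ref{T}(iii) and \eqref{doub}, $u\to0$ locally uniformly in $M\setminus Y$. Finally, $\{u>\epsilon\}=\{v>\epsilon\}$ for small $\lambda$ by \eqref{hi}, and we apply Lemma \ref{thin} to $v/\epsilon$.
\end{proof}

\section{Gluing the dipoles}

In this section $X$ is nonempty and perfect, and $\Capk(X)=0$.

\subsection{Choice of the generations}
Put $C_1=2C_0^p$ and $\Lambda=(C_1+1)C_0+2$. Fix $R$ so large that $(2\Lambda)^pC_0R^{-1/2}\le1$ and that Lemma \ref{err} below holds. We construct generations of dipoles $I_1,I_2,\dots$ by Proposition \ref{gen}, with associated functions $u_m$ and $\underline v_m$. We write $s_m=u_1+\dots+u_m$ and $s_0=0$.

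Suppose that the first $m-1$ generations and positive numbers $\tau_1,\dots,\tau_{m-1}$ have been chosen. Let $P_{m-1}$ be the finite set of their poles. Choose a dyadic number $\rho_m\le2^{-m}$, smaller than all earlier $\lambda_i$, such that
$$Y_m=\{x\in X:d(x,P_{m-1})\ge\rho_m\}$$
is nonempty; thus $Y_1=X$. Let $O_m$ be the $\rho_m/2$-neighborhood of $Y_m$, and put $D_m=\sup_{O_m}(2\Lambda s_{m-1})^p$. Choose $\epsilon_m>0$ with $(2\Lambda)^pp\,m^{p-1}\epsilon_m\le2^{-m}\tau_j$ for all $j<m$.

Apply Proposition \ref{gen} to $Y_m$ with a small $\lambda$. By Lemma \ref{T}(i) with exponent $\delta/2$, we can then choose $\tau_m$ with
$$0<\tau_m\le\min u_m,\qquad \tau_mT(u_m^{p-1})\le u_m^{1/2}.$$
Define $\xi_m=1-\sum_{i\in I_m}\chi(3\varrho_i/R)$ and
$$q_m=(2\Lambda)^p\xi_mu_m^p+D_m1_{\{u_m>\epsilon_m\}}+\tau_mu_m^{p-1},\qquad \bar h_m=C_1u_m^p+q_m .$$
We write $\bar h_{<m}$ and $\bar h_{\le m}$ for the partial sums of the $\bar h_l$. We take $\lambda$ so small that the following conditions hold.
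\begin{enumerate}
\item[G1)] The balls $B_i$, $i\in I_m$, lie in $O_m$, and $u_m\le\min\{\epsilon_m,2^{-m}\}$ outside $O_m$.
\item[G2)] $T\bar h_m\le\Lambda u_m$.
\item[G3)] $T(\min\{\bar h_m,\bar h_{<m}\})\le2^{-m}$.
\item[G4)] $\sum_{j\ge m}a_{\underline v_m}(x,r_j)\ge c_R/2$ for all $x\in Y_m$.
\end{enumerate}
Condition G1 follows from (d), G2 from (b) and (d), and G4 from (c), (d) and \eqref{doub}. For G3, fix a small $\epsilon\le\epsilon_m$. On $\{u_m\le\epsilon\}$ we have $\bar h_m\le C\epsilon^p$. For small $\lambda$ the set $\{u_m>\epsilon\}$ lies in $O_m$, where $\bar h_{<m}$ is bounded, and so (d) applies. Lemma \ref{err} imposes one more upper bound on $\lambda$, which depends only on earlier choices.

By G1, $s=\sum u_m$ is finite and continuous on $M\setminus X$, and the balls $B_i$ are locally finite there. Hence
$$q=\Lambda^p\sum_m\xi_m(s_m^p-s_{m-1}^p)$$
is continuous on $M\setminus X$. Consider separately the cases $u_m\ge s_{m-1}$, $\ \epsilon_m<u_m<s_{m-1}$ and $u_m\le\min\{\epsilon_m,s_{m-1}\}$. They give
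$$\Lambda^p(s_m^p-s_{m-1}^p)\le(2\Lambda)^pu_m^p+D_m1_{\{u_m>\epsilon_m\}}+2^{-m}\sum_{j<m}\tau_ju_j^{p-1}.$$
Therefore $q\le\sum q_m$.

\subsection{The fixed point}
The unknowns are a continuous function $\psi$ on $M\setminus X$ with $0\le\psi\le q$, and a function $V_i\in\mathcal V$ for each dipole. They range over a closed convex subset $\mathcal K$ of a Fr\'echet space. Given the unknowns, put
$$H_i=\cL(U_iV_i),\qquad \chi_i=\chi(2\varrho_i/R),\qquad \underline h=\max_i\chi_iH_i,\qquad h=\underline h+\psi .$$
We set $h=0$ on the null set $X$, so that $h$ is lower semicontinuous. By \eqref{H} and (a), $\chi_iH_i\le C_1u_m^p$ for $i\in I_m$. Hence $h\le\sum\bar h_m$. Define
$$v=Th,\qquad v_m=T(\min\{h,\bar h_{\le m}\}),\qquad v_0=0.$$
By G2,
\begin{equation}\label{sand}
v_m\le\Lambda s_m,\qquad v_m\le v\le v_m+\Lambda(s-s_m).
\end{equation}
For $i\in I_m$ we define a function on the cylinder by
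$$e_i=\chi(\varrho_i/R)\Big[(v_m/U_i)^p-V_i^p+\cL_{cyl}V_i-U_i^{-p}H_i\Big].$$

\begin{lemma}\label{err}
If $R$ is large and $\lambda$ is small enough in each generation, then $e_i\in\mathcal E$ for all $i$ and all values of the unknowns.
\end{lemma}
\begin{proof}
Let $i\in I_m$ and $h'=\min\{h,\bar h_{\le m}\}$. We write $C_m$ for constants that depend on the choices made before $\lambda$ in generation $m$. On $B_i\setminus X$,
$$\chi_iH_i\le h'\le\chi_iH_i+q_m+\bar h_{<m}+\sum_{l>m}\min\{\bar h_l,\bar h_{<l}\}.$$
Since $\gamma p=2\delta+3$, it follows from (a) and \eqref{H} that
\begin{align*}
|h'-H_i|\le{}&C\lambda_i^{-\delta-2}\big(\varrho_i^{-2\delta-3}+K^{-\delta-2}\big)1_{\{\varrho_i\ge R/2\}}\\
&+\tau_mu_m^{p-1}+C_m+\sum_{l>m}\min\{\bar h_l,\bar h_{<l}\}.
\end{align*}
We apply $T1_{B(x,r)}\le Cr^2$ to dyadic shells, and recall that $K^{-\delta}=R^{-2\delta-1}$. This shows that the first term, restricted to $B_i$, has potential at most $CR^{-2\delta-1}\lambda_i^{-\delta}$. By the choice of $\tau_m$ and by G3, the other terms have potential at most $u_m^{1/2}+C_m$. On $\partial B_i$, \eqref{sand} and (a) give $v_m+U_iV_i\le C(K\lambda_i)^{-\delta}+C_m$. So Lemma \ref{comp} yields
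$$|v_m-U_iV_i|\le CR^{-2\delta-1}\lambda_i^{-\delta}+u_m^{1/2}+C_m\quad\mbox{in }B_i .$$
On $\{\varrho_i\le8R\}$ we have $U_i\ge cR^{-2\delta}\lambda_i^{-\delta}e^{\delta|t|}$ and $u_m\le C\lambda_i^{-\delta}e^{\delta|t|}$. Hence, for small $\lambda$,
\begin{equation}\label{C0}
|v_m/U_i-V_i|\le CR^{-1}e^{-2\theta|t|}\quad\mbox{on }\{\varrho_i\le8R\}.
\end{equation}

Now let $\varrho_i(x)\le4R$, and let $2r$ be the distance from $x$ to $\{x_i,y_i\}$. By (a), for small $\lambda$ we have $h'\le Cu_m^p+C_m\le Cr^{-2}U_i(x)$ on $B(x,r)$. By Lemma \ref{T}(iv) and \eqref{C0}, $v_m/U_i$ differs from its value at $x$ by at most $C(d_x/r)^{1/2}$ on $B(x,r/4)$. This ball contains a ball of the cylinder of radius $c/R$, and on it $d_x/r\le CR\,d_{cyl}(x,\cdot)$. Therefore
$$\chi(\varrho_i/R)\big[(v_m/U_i)^p-V_i^p\big]$$
has $C^{0,1/2}$ norm at most $CR^{1/2}$ on the cylinder. Interpolating with \eqref{C0}, its norm $\|\cdot\|_{0,\theta}$ is at most $CR^{-1/4}$. By \eqref{H}, the rest of $e_i$ has norm $O_R(\lambda)$. So $\|e_i\|_{0,\theta}\le\varepsilon^2$ for $R$ large and $\lambda$ small.
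\end{proof}

Define $\mathcal F:\mathcal K\to\mathcal K$ by
$$\mathcal F\big(\psi,(V_i)\big)=\Big(\min\{(v^p-\underline h)_+,\,q\},\ \big(S(V_i,e_i)\big)\Big).$$

\begin{lemma}\label{fix}
The map $\mathcal F$ has a fixed point, and at a fixed point $v=T(v^p)$.
\end{lemma}
\begin{proof}
Let a neighborhood $O$ shrink to $X$. By Lemma \ref{thin} and Section \ref{zero}, $T1_O\to0$ uniformly. For fixed $m$ and every $\epsilon>0$ we have $\bar h_{\le m}\le C_\epsilon+\epsilon\sum_{y\in P_m}d_y^{-\gamma-2}$. So $T(1_O\bar h_{\le m})\to0$ locally uniformly in $M\setminus P_m$. By G2, also $T(1_O\sum\bar h_m)\to0$ locally uniformly in $M\setminus X$.

If the unknowns converge, then $h$ converges locally uniformly in $M\setminus X$. By the preceding paragraph, $v$ converges locally uniformly in $M\setminus X$, and $v_m$ does so in $M\setminus P_m$. Hence $\mathcal F$ is continuous. Its image is relatively compact, by Lemma \ref{T}(iv) and the compactness of $\mathcal V$. The Schauder--Tychonoff theorem gives a fixed point.

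At a fixed point, Lemma \ref{cyl} and the definition of $e_i$ show that $H_i=v_m^p$ on $\supp\chi_i$ for $i\in I_m$. In particular $\underline h\le v^p$. Given $x\in M\setminus X$, let $m$ be the last index with $\xi_m(x)<1$, or $m=0$ if there is none. Then $\underline h(x)\ge v_m(x)^p$. By \eqref{sand} and convexity, at $x$ we have
$$0\le v^p-\underline h\le\big(v_m+\Lambda(s-s_m)\big)^p-v_m^p\le\Lambda^p(s^p-s_m^p)\le q .$$
So $\psi=v^p-\underline h$, that is, $h=v^p$ on $M\setminus X$.
\end{proof}

We can now finish the proof of the Main Theorem. The implication $(1)\Rightarrow(2)$ is trivial. By Proposition \ref{nec}, only $(4)\Rightarrow(1)$ remains.

\begin{theorem}
Let $g_0$ be $k$-admissible, $2\le2k<n$, and let $X$ be a nonempty perfect set with $\Capk(X)=0$. Then $\cL v=v^p$ has a smooth admissible solution on $M\setminus X$ for which $g_v$ is complete.
\end{theorem}
\begin{proof}
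Let $v$ be given by Lemma \ref{fix}. It is lower semicontinuous on $M$, continuous on $M\setminus X$, and bounded below by a positive constant.

{\it Regularity.} Fix $x\notin X$. Let $\vartheta$ be a smooth function with bounded derivative, lying between two positive constants, with $\vartheta(a)=a^p$ for $a$ near $v(x)$. Let $\eta$ be a cutoff equal to $1$ near $x$. We take its support so small that $\vartheta(v)=v^p$ on it and $\sup|\vartheta'|\cdot\sup T\eta\le1/2$. Choose smooth positive functions $\varphi_j$ increasing to $v^p$. By Lemma \ref{exist} there are smooth admissible solutions of
$$\cL w_j=\eta\,\vartheta(w_j)+(1-\eta)\varphi_j .$$
The continuous functions $z_j=T(\eta v^p+(1-\eta)\varphi_j)$ increase to $v$, uniformly on $\supp\eta$ by Dini's theorem. Also $|w_j-z_j|\le\frac12\sup_{\supp\eta}|w_j-v|$. Hence $w_j\to v$ uniformly on $\supp\eta$. Near $x$ we have $\cL w_j=\vartheta(w_j)$, so by Theorem \ref{chen} the convergence is smooth there. Thus $v$ is smooth and admissible near $x$, and $\cL v=v^p$.

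{\it Completeness.} Let $x\in X$ and $m\ge1$. By \eqref{H}, $h\ge\frac12U_i^p$ almost everywhere on $\{\varrho_i\le R\}$. Hence $v\ge c\,\underline v_m$. If $x\in Y_m$, G4 gives $\sum_{j\ge m}a_v(x,r_j)\ge c\,c_R$. If $x\notin Y_m$, then $x$ is within $\rho_m$ of an earlier pole, and so $h\ge c\rho_m^{-\delta-2}$ almost everywhere on $B(x,2\rho_m)$. In this case Lemma \ref{T}(ii) gives $a_v(x,\rho_m)\ge c$. Thus the tails of the series $\ell_v(x)$ do not tend to zero, and $\ell_v=\infty$ on $X$.

A divergent curve in $M\setminus X$ of finite $g_v$-length would have finite $g_0$-length, and so it would converge to a point $x\in X$. For all large $j$ it would cross the annulus $B(x,r_j)\setminus B(x,r_{j+1})$, with $g_v$-length at least $a_v(x,r_j)/2$. This contradicts $\ell_v(x)=\infty$.
\end{proof}

\section{Singular sets of small dimension}

For $\phi$ on $\mathbb R^n$ write $A(\phi)=\nabla^2\phi+d\phi\otimes d\phi-\frac12|d\phi|^2I$. Nayatani's metric \cite{Na} corresponds to $\phi=-\frac1s\log\int|z-y|^{-2s}d\mu(y)$. It has nonnegative scalar curvature for $s\le(n-2)/2$. However, $A(\phi)$ may have one negative eigenvalue that is about $s$ times larger in size than the others, and this violates admissibility for $k\ge2$. We write $\phi$ as a minimum over probability vectors and add a convex penalty that reduces this ratio to order $\sqrt n$.

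We use the following criterion, in which $|A|$ is the Hilbert--Schmidt norm:
\begin{equation}\label{round}
\tr A>3k|A|\quad\Longrightarrow\quad A\in\Gamma .
\end{equation}
Indeed, if $|A|=1$, Newton's identities give $j\sigma_j\ge(\tr A)\sigma_{j-1}-\sum_{i\ge2}|\sigma_{j-i}|$. By induction, $\sigma_j\ge2\sigma_{j-1}>0$ for $j\le k$.

\begin{proposition}\label{pen}
There is an absolute constant $C_2$ such that the following holds. Put $\epsilon=n^{-1/2}$, $s=(1-\epsilon)n/2$ and $\beta=2-C_2k^2\epsilon$, and suppose $\beta>1$. Let $y_1,\dots,y_N\in\mathbb R^n$, $r>0$ and $\rho_i=(r^2+|z-y_i|^2)^{1/2}$. There are smooth functions $\phi$ and $V$ on $\mathbb R^n$, with $\min\rho_i^{-2}\le V\le\max\rho_i^{-2}$, such that:
\begin{enumerate}
\item[(i)] $\phi\le\beta\log\rho_i+C$ for all $i$;
\item[(ii)] $\phi\ge-s^{-1}\log N-C_J$ wherever all the $\rho_i$ lie in a given compact interval $J\subset(0,\infty)$;
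\item[(iii)] $|\nabla\phi|^2+|\nabla^2\phi|\le C_nV$ and $A(\phi)-\epsilon VI\in\Gamma$.
\end{enumerate}
\end{proposition}
\begin{proof}
In this proof $c$ and $C$ are absolute constants; in particular they do not depend on $n$.

{\it Step 1: definition of $\phi$.} Put $\theta_i=\log\rho_i$ and $\xi_i=\nabla\theta_i$. Then $|\xi_i|\le\rho_i^{-1}$ and $\nabla^2\theta_i=\rho_i^{-2}I-2\xi_i\otimes\xi_i$. Let $\omega(t)$ be the multiple of $1/\cosh3t$ with integral one, and let $\omega_1\in C_c^\infty(\mathbb R)$ have integral one. For $\tau\in\mathbb R$ define
$$W_i(z,\tau)=\big(\omega(\theta_i-\tau),\ e^\tau\omega_1(\theta_i-\tau)\,\xi_i\big)\in\mathbb R\times\mathbb R^n .$$
For every unit vector $e$,
\begin{equation}\label{W}
|\partial_e^jW_i|\le C\rho_i^{-j}\omega(\theta_i-\tau),\qquad j=0,1,2.
\end{equation}

For a probability vector $\pi=(\pi_i)$, let $\EE$ denote the average over $i$ with weights $\pi_i$. Write $(q,m)=\EE W$, so that $|m|\le Cq$. The function $\mathcal G(q,m)=q\log q+|m|^2/q$ is convex. In the region $|m|\le Cq$ it satisfies
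\begin{equation}\label{G}
c|Y|^2/q\le D^2\mathcal G(Y,Y)\le C|Y|^2/q,\qquad D\mathcal G=(\log q,0)+O(1).
\end{equation}
Define
$$\Psi(z,\pi)=\int_{\mathbb R}\mathcal G(\EE W)\,d\tau,\qquad \Phi=\beta\,\EE\theta+\frac1s\,\EE\log\pi+\epsilon\Psi,\qquad \phi(z)=\min_\pi\Phi(z,\pi).$$
The ratios $\omega(\theta_i-\tau)/\omega(\theta_j-\tau)$ are bounded in $\tau$, so $\Psi$ is smooth up to the boundary of the simplex. It is convex in $\pi$. Because of the entropy term, the minimizer $\pi(z)$ is unique, interior and nondegenerate. Hence $\pi$ and $\phi$ are smooth. We put $V=\EE\rho^{-2}$.

Testing with a vertex of the simplex gives (i). Part (ii) follows from $\EE\log\pi\ge-\log N$, since under its hypothesis $q$ is comparable to $\omega$.

{\it Step 2: the second variation.} Fix $z$ and a unit vector $e$. Put $b_i=\partial_e\log\pi_i$, so that $\EE b=0$. Since $\pi$ is a critical point, $\partial_e^2\phi$ is the second derivative of $\Phi$ along the path $t\mapsto(z+te,\pi(1+tb))$:
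\begin{equation}\label{second}
\partial_e^2\phi=\beta\,\EE\partial_e^2\theta+2\beta\,\EE(b\,\xi\cdot e)+s^{-1}\EE b^2+\epsilon\Psi''.
\end{equation}
Here, with $Y=\EE(bW)+\EE\partial_eW$,
$$\Psi''=\int D^2\mathcal G(Y,Y)\,d\tau+\int D\mathcal G\cdot\big(2\EE(b\,\partial_eW)+\EE\partial_e^2W\big)\,d\tau .$$

We have $|\partial_\tau\log q|\le3$, and $\int\partial_e^j[\omega(\theta_i-\tau)]\,d\tau=0$ for $j=1,2$. So \eqref{W} and \eqref{G} give
$$\Big|\int D\mathcal G\cdot\partial_e^jW_i\,d\tau\Big|\le C\rho_i^{-j},\qquad j=1,2.$$
For $j=1$ we write this integral as $\zeta_i\cdot e$. The vectors $\zeta_i$ do not depend on $e$, and they satisfy $|\zeta_i|\le C/\rho_i$ and $\nabla\phi=\beta\,\EE\xi+\epsilon\,\EE\zeta$.

Put $\eta=\EE(b\xi)$. It is the integral over $\tau$ of $e^{-\tau}$ times the vector component of $\EE(bW)$. Since $\int e^{-2\tau}q\,d\tau=CV$, the Cauchy--Schwarz inequality gives
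$$|\eta|^2\le CV\int\frac{|\EE(bW)|^2}q\,d\tau,\qquad \int\frac{|\EE\partial_eW|^2}q\,d\tau\le CV .$$
Therefore, for an absolute constant $c_1>0$,
\begin{equation}\label{Psi}
\Psi''\ge c_1|\eta|^2/V+2\EE(b\,\zeta\cdot e)-CV .
\end{equation}
Comparing $\phi$ with $\Phi(\cdot,\pi)$ for frozen $\pi$, the same estimates give $\partial_e^2\phi\le CV$.

{\it Step 3: admissibility.} Divide $\xi$, $\zeta$, $b$ and $\nabla\phi$ by $\sqrt V$, and divide second derivatives by $V$. Thus we may assume $V=1$. Let $\Sigma$ be the covariance matrix of $\xi$, with eigenvalues $\varsigma_j$. Then $\tr\Sigma\le1-|\EE\xi|^2$. In an eigenbasis of $\Sigma$, Bessel's inequality gives $\EE b^2\ge\sum_{\varsigma_j>0}\eta_j^2/\varsigma_j$, and $\eta_j=0$ if $\varsigma_j=0$. Completing squares, we obtain
$$2\beta\,\eta\cdot e+\frac2n\EE b^2+c_1\epsilon|\eta|^2\ge-Q(e,e),\qquad \frac{2\epsilon}n\EE b^2+2\epsilon\,\EE(b\,\zeta\cdot e)\ge-\frac{\epsilon n}2\EE(\zeta\cdot e)^2,$$
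where $Q$ is diagonal in this basis, with entries
$$Q_j=\frac{\beta^2n\varsigma_j/2}{1+c_1\epsilon n\varsigma_j/2}.$$
These entries satisfy $Q_j+c_1\epsilon Q_j^2/4\le\beta^2n\varsigma_j/2$. Hence
\begin{equation}\label{Q}
\tr Q+3k|Q|\le\tfrac12n\beta^2\tr\Sigma+Ck^2\sqrt n .
\end{equation}

Since $1/s\ge2(1+\epsilon)/n$, \eqref{second} and \eqref{Psi} give
$$\nabla^2\phi\ge(\beta-C\epsilon)I-Q-Q',\qquad Q'=2\beta\,\EE(\xi\otimes\xi)+\tfrac12\epsilon n\,\EE(\zeta\otimes\zeta).$$
Here $Q'\ge0$ and $|Q'|\le\tr Q'\le C\sqrt n$. This completes the proof of the first bound in (iii). It also shows that $A(\phi)-\epsilon I\ge A':=\kappa I-Q-Q'$, where
$$\kappa=\beta-\tfrac12\beta^2|\EE\xi|^2-C\epsilon\ge\tfrac12\beta^2\tr\Sigma+\beta(1-\beta/2)-C\epsilon,\qquad |\kappa|\le C .$$
By \eqref{Q},
$$\tr A'-3k|A'|\ge n\beta(1-\beta/2)-Ck^2\sqrt n\ge(C_2/2-C)k^2\sqrt n .$$
This is positive for large $C_2$, and \eqref{round} finishes the proof.
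\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
(a) By Section \ref{zero} we may assume that $X\subset B(x,r_*/8)$ for a fixed small radius $r_*$. Choose $d$ strictly between $\dim_{\mathcal H}X$ and the threshold. We claim that there is $\kappa>0$ with the following property. For small $r$ and any $N\le r^{-d}$ points $y_i\in B(x,r_*/4)$, there is $w\in\cS$ with
\begin{equation}\label{claim}
w\ge r^{-\delta}\ \mbox{ on }\bigcup_iB(y_i,2r),\qquad \int_Mw\le Cr^\kappa .
\end{equation}
If $d<\delta$, we take a multiple of $r^{\gamma-\delta}\sum w_{y_i,r}$, with an exponent $\gamma\in(\delta+d,2\delta)$ in Lemma \ref{T}(i).

Otherwise $0<d<n/2-C_*k^2\sqrt n$. With $C_*=C_2+1$, this gives $\beta>1$ and $d<s(\beta-1)$. We apply Proposition \ref{pen} in normal coordinates at $x$. On $B(x,r_*)$ we have $V\ge cr_*^{-2}$, so the Schouten tensor of $e^{-2\phi}g_0$ is $A(\phi)+O(r_*^2V)$. By (iii), $e^{-\delta\phi}$ is admissible there if $r_*$ is small. On $B(x,r_*)\setminus B(x,r_*/2)$, (ii) and (iii) give $e^{-\delta\phi}\le CN^{\delta/s}$ and $|\nabla\phi|+|\nabla^2\phi|\le C$. Hence $e^{-\delta\phi}$ has an extension whose minimum is at most $CN^{\delta/s}$. We multiply this extension by $Cr^{\delta(\beta-1)}$. By (i) and \eqref{wh} we obtain \eqref{claim}, with $\kappa=\delta(\beta-1-d/s)$.

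For any $J$ we can cover $X$ by finitely many balls with dyadic radii at most $2^{-J}$, such that the sum of the $d$-th powers of the radii is at most $1$. At most $r_j^{-d}$ of these balls have radius $r_j$. Let $w$ be the sum of the functions \eqref{claim}, one for each radius. Then $\ell_w\ge1$ on $X$ and $\int w\le C2^{-\kappa J}$. So $\Capk(X)=0$.

(b) Small pieces of a submanifold lie in closed submanifolds of the same dimension. By Section \ref{zero} we may therefore assume that $X$ is a closed submanifold of dimension $l$. Let $d$ now denote the distance to $X$, and put $\rho=(r^2+d^2)^{1/2}$. Near $X$, the Schouten tensor $A$ of $\rho^{-2}g_0$ satisfies
$$\rho^2A=\nabla^2(d^2/2)-\frac{d^2}{\rho^2}\big(\nabla d\otimes\nabla d+\tfrac12I\big)+O(\rho^2)\ge\Pi-\nabla d\otimes\nabla d-\tfrac12I+O(\rho),$$
where $\Pi$ is the projection onto the normal directions. The main term has the eigenvalues of the Schouten tensor of $\mathbb S^{n-l-1}\times\mathbb H^{l+1}$. So, for small $r$, the function $\rho^{-\delta}$ is admissible in a fixed tubular neighborhood of $X$. It has extensions $w$ with $\int w\le C$ and with $\ell_w\ge c\log(1/r)$ on $X$. Letting $r\to0$ and rescaling gives $\Capk(X)=0$.
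\end{proof}

\end{document}
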